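\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\uns}{\mathrm{uns}}
\newcommand{\sta}{\mathrm{sta}}
\newcommand{\an}{\mathrm{an}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Implosion for the relativistic hard-sphere Boltzmann equation in $\T^3$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

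\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional relativistic Boltzmann equation for hard spheres of any mass $m\ge0$ has solutions that start from a smooth local equilibrium and whose particle density becomes infinite at one point in finite time. They follow a self-similar implosion of the radiation fluid that is fast enough to drive the Knudsen number to zero. The proof carries the repulsivity method of \cite{CGSS} over to a spacelike foliation adapted to the fluid.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the relativistic Boltzmann equation for particles of mass $m\geq0$,
\begin{equation}\label{eq:RB}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad
Q(F,G)(p)=\int_{\R^3}\int_{\mathbb S^2}B\,\big[F(p')G(q')-F(p)G(q)\big]\,d\omega\,dq .
\end{equation}
Here $x\in\T^3$ or $\R^3$, $p\in\R^3$, $p^0=\sqrt{m^2+|p|^2}$ and $v=p/p^0$. A collision $(p,q)\to(p',q')$ conserves the total four-momentum, and $\omega$ is the direction of $p'$ in the centre-of-momentum frame. The kernel is
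\begin{equation}\label{eq:B}
B=\frac{\mf g\sqrt{\mf s}}{p^0q^0}\,\sigma,\qquad \mf s=(p^0+q^0)^2-|p+q|^2,\qquad \mf g=\sqrt{\mf s-4m^2},\qquad 0<\sigma_0\le\sigma\le\sigma_1,
\end{equation}
where the cross section $\sigma$ is a measurable function of $\mf g$ and of the scattering angle. \emph{Hard spheres}, also called hard balls, correspond to constant $\sigma$.

The question we address is whether a smooth solution can \emph{implode}, meaning that the particle density $\mathsf n=\int F\,dp$ becomes infinite in finite time.

\subsection{Historical Background}

Local existence for the relativistic Boltzmann equation goes back to Bichteler \cite{Bi}; see \cite{LNST} for recent work on massless particles. Dudy\'nski--Ekiel-Je\.zewska analyzed the linearized operator \cite{DE1} and obtained global renormalized solutions \cite{DE2}. Glassey--Strauss \cite{GS} constructed global classical solutions near equilibrium, and the spatially homogeneous problem is globally solvable \cite{SY}. Speck--Strain \cite{SS} justified the fluid limit while the Euler solution remains smooth. As in the Newtonian case, it has remained open whether large smooth inhomogeneous data stay smooth. The only blow-up result we know in the relativistic setting, due to Andr\'easson--Calogero--Illner \cite{ACI}, concerns the equation with the loss term removed.

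For fluids, smooth implosions were discovered by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}. Further profiles were found by Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} and, for the monatomic gas, by Shao--Wang--Wei--Zhang \cite{SWWZ}. Cao-Labora--G\'omez-Serrano--Shi--Staffilani \cite{CGSS} proved stability up to finite codimension without symmetry. Shao--Wei--Zhang \cite{SWZ} constructed smooth imploding profiles for the relativistic Euler equations.

Bedrossian--Chen--Gualdani--Ji--Vicol--Yang \cite{BCGJVY} were the first to lift an implosion to a collisional kinetic equation. They treated the Newtonian Landau equation with potentials of exponent $\sqrt3<\gamma\le2$. Jiang--Shao--Wei--Zhang--Zhou \cite{JSWZZ} then proved blow-up for the Newtonian cut-off Boltzmann equation with kernel $|v-v_*|^\gamma$ in the same range. Both results are for rotation invariant solutions, and both exclude hard spheres ($\gamma=1$) and all inverse power laws. Golding--Henderson--Silvestre \cite{GHS} showed that the threshold $\sqrt3$ cannot be lowered with the known isentropic Newtonian profiles.

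\subsection{Main result}

We answer the global regularity question for \eqref{eq:RB} in the negative. For every $m\ge0$ and every cross section as in \eqref{eq:B}, hard spheres included, we construct imploding solutions from:
\begin{enumerate}
\item smooth periodic local equilibria (\textbf{Theorem \ref{th:periodic}});
\item smooth local equilibria on $\R^3$ that equal a global equilibrium outside a ball (\textbf{Theorem \ref{th:euclidean}}).
\end{enumerate}
We make no claim about Newtonian hard spheres.

Relativity helps for the following reason. A very hot gas behaves as a radiation fluid. If it implodes at $t=0$ with temperature $|t|^{-\beta}$, its core has size $|t|$ and density $|t|^{-3\beta}$. The Knudsen number is then $|t|^{3\beta-1}$, so collisions dominate exactly when $\beta>1/3$. Smooth profiles are subject to the constraint $\beta<1-1/\sqrt3\approx0.42$ \cite[Section 2]{SWZ}, which leaves a window. To use it we must resolve three difficulties.

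The first is the profile. In \cite{SWZ} the ratio of the eigenvalues at the sonic point lies between $3$ and $4$, whereas $\beta>1/3$ forces this ratio to exceed $8$. We construct a suitable profile in the Appendix, without computer assistance. Shooting between consecutive resonances comes from \cite{MRRS,BCG}. The link between a divergent center manifold and the position of the analytic orbit at a nearby node is studied in \cite{Ro,KS}. We obtain the signs we need from a positivity property of the Taylor coefficients and Pringsheim's theorem.

The second is linear stability. The key idea of \cite{CGSS} is to commute the linearized equations with the full tensor $\nabla^k$. The terms of size $k$ then form a quadratic form, which is positive under a radial and an angular repulsivity condition. We use this idea with covariant derivatives, on hypersurfaces orthogonal to the fluid and in a conformally rescaled metric. In this geometry both conditions follow from the elementary bound \eqref{eq:profile_prop}. Outside the sonic sphere we use a decreasing weight, as in \cite{CCSV}. Since all speeds are at most $1$, we can bend the hypersurfaces so that they cross $t=0$. The whole analysis then takes place on a compact domain.

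The third is the coupling with the kinetic part. It must be uniform in the ratio of mass to temperature, which tends to zero, and it must accommodate large variations of the temperature. We split the perturbation into two pieces with different weights, following Caflisch \cite{Ca}. As in \cite{BCGJVY,JSWZZ}, a cancellation between the macroscopic and microscopic equations prevents a loss of derivatives.

\subsection{Setup of the problem}

Greek indices are raised with $\eta=\mathrm{diag}(-1,1,1,1)$. A \emph{local J\"uttner distribution}, or local equilibrium, is a function $\exp(\mathsf a(x)+\vartheta_\nu(x)p^\nu)$ with $\vartheta$ future directed and timelike. If $m=0$, $T>0$ and $u$ is a future directed unit vector, the particle current and energy-momentum tensor of $\exp(u_\nu p^\nu/T)$ are $8\pi T^3u^\lambda$ and $8\pi T^4(4u^\lambda u^\nu+\eta^{\lambda\nu})$. Their conservation is the Euler system for a radiation fluid:
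\begin{equation}\label{eq:Euler}
\p_\lambda(T^3u^\lambda)=0,\qquad \p_\lambda\big(T^4(4u^\lambda u^\nu+\eta^{\lambda\nu})\big)=0 .
\end{equation}
The second equation implies the first. The first implies the second when the one-form $Tu_\nu dx^\nu$ is closed.

Let $r=|x|$. In the cone $t<-r$ we put $t=-e^{-\varsigma}\cosh\rho$ and $r=e^{-\varsigma}\sinh\rho$, so that
\begin{equation}\label{eq:Milne}
e^{2\varsigma}\eta=-d\varsigma^2+d\rho^2+\sinh^2\!\rho\;d\Omega^2 .
\end{equation}
We look for solutions of the form
\begin{equation}\label{eq:ansatz}
\bar T=e^{\beta\varsigma}\,\mc T(\rho),\qquad \bar u=e^{\varsigma}\big(\cosh\Psi(\rho)\,\p_\varsigma+\sinh\Psi(\rho)\,\p_\rho\big),\qquad \Psi(0)=0 .
\end{equation}
Closedness of $\bar T\bar u_\nu dx^\nu$ and the first equation in \eqref{eq:Euler} become
\begin{equation}\label{eq:ODE}
(\log\mc T)'=(1-\beta-\Psi')\tanh\Psi,\qquad (2-\cosh2\Psi)\,\Psi'=3(1-\beta)-\sinh2\Psi\,\coth\rho .
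\end{equation}

\begin{proposition}\label{prop:profile}
There exist $\beta\in(\frac13,1-\frac1{\sqrt3})$ and a smooth spherically symmetric solution $(\bar T,\bar u)$ of \eqref{eq:Euler} on $\{t<|x|\}$, with $\bar T>0$ homogeneous of degree $-\beta$ and $\bar u$ homogeneous of degree $0$. It has the form \eqref{eq:ansatz} for $t<-|x|$, and for some $\rho_1>0$,
\begin{equation}\label{eq:profile_prop}
0<\Psi'<1\ \text{ on }[0,\rho_1],\qquad \tanh\Psi>1/\sqrt3\ \text{ on }(\rho_1,\infty).
\end{equation}
\end{proposition}

We fix this profile. For $c>0$ and $n\geq0$ let
\[
\|F\|_{\mc X^n_c}^2=\int e^{2cp^0}\|F(\cdot,p)\|_{C^n_b}^2\,dp .
\]
We call a solution \emph{smooth} on a time interval if, on each compact subinterval and for some $c>0$, it is bounded in every $\mc X^n_c$ together with each of its time derivatives. Let $\T^3_L$ be the torus with fundamental domain $[-L,L]^3$.

\begin{theorem}\label{th:periodic}
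Let $m\ge0$ and assume \eqref{eq:B}. Let $L$ be sufficiently large and then $\eps_0>0$ sufficiently small. There is a local J\"uttner distribution $F_{\rm in}$ with $C^\infty$ parameters on $\T^3_L$ such that the solution of \eqref{eq:RB} with $F|_{t=-1}=F_{\rm in}$ is smooth and positive on $[-1,0)$. Its density is bounded outside every neighborhood of $(t,x)=(0,0)$, and near that point
\begin{equation}\label{eq:density}
\mathsf n(t,x)=\frac{8\pi}{\eps_0}\,(\bar T^3\bar u^0)(t,x)\,\Big(1+O\big((|t|+|x|)^{2\beta-\frac23}\big)\Big).
\end{equation}
In particular $|t|^{3\beta}\mathsf n(t,0)$ has a positive limit as $t\to0^-$. Moreover, with $\Theta_0=(1+m)/\eps_0$, for all $t<0$ and $x\in\R^3$,
\begin{equation}\label{eq:limit}
\lim_{\lambda\to0^+}\eps_0\Theta_0^3\,F\big(\lambda t,\lambda x,\Theta_0\lambda^{-\beta}P\big)=\exp\Big(\frac{\bar u_iP^i-\bar u^0|P|}{\bar T}(t,x)\Big)\qquad\text{in }L^1(dP).
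\end{equation}
\end{theorem}

\begin{theorem}\label{th:euclidean}
The conclusions of Theorem \ref{th:periodic} also hold on $\R^3$, for a datum $F_{\rm in}$ that coincides with a global J\"uttner distribution outside a ball.
\end{theorem}

\begin{remark}
By Lemma \ref{lem:local}, the solution is unique among mild solutions for which $\int\sup_{t,x}|F|\,dp$ is finite on compact time intervals. Hence these data admit no global solution in that class. If $m>0$ and $\sigma$ is continuous, our solution is also classical in the pointwise sense. We do not study its differentiability in $p$.
\end{remark}

\begin{remark}
If $F$ solves \eqref{eq:RB}, so does $\lambda F(\lambda t,\lambda x,p)$. Implosion therefore occurs on cubic tori of every size. The construction imposes no symmetry on the perturbation and is stable up to finitely many directions; see Remark \ref{rem:codim}.
\end{remark}

\begin{remark}
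Consider the relativistic Vlasov--Maxwell--Boltzmann system for two species with equal masses, opposite charges and a common cross section \eqref{eq:B}. It is solved by $F_+=F_-=F/2$ with zero electromagnetic field. So this system also has imploding solutions.
\end{remark}

\subsection{Structure of the proof of Theorems \ref{th:periodic} and \ref{th:euclidean}}\label{sec:structure}

We first reduce \eqref{eq:RB} to a problem on a fixed torus for an infinite time.

\textbf{The foliation.} Fix $\rho_2>\rho_1$ and consider the cap
\begin{equation}\label{eq:cap}
\varsigma=\varsigma_0+\int_0^\rho\tanh\Psi,\qquad 0\le\rho\le\rho_2 .
\end{equation}
It is orthogonal to $\bar u$, and it is a smooth spacelike radial graph $t=h(r)$. Along it $t/r=-\coth\rho$ increases, so $rh'-h>0$. We denote by $R_s$ the value of $r$ at $\rho=\rho_1$.

Continue $h$ by bending it upwards until its slope is a constant in $(0,1)$. Since $(rh'-h)'=rh''$, this can be done keeping $rh'-h>0$. For $\varsigma_0$ large we may also keep $h>-1$. After $h$ passes the value $3$, we flatten it to the constant $4$. We obtain a smooth radial function with
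\[
\sup|\nabla h|<1,\qquad -1<h(y)<|y|,\qquad y\cdot\nabla h-h>0\ \text{ on the ball }\{h\le3\},\qquad h=4\ \text{ for }|y|\ge R_1 .
\]
For $L\gg R_1$ we regard $h$ as a function on $\T^3_L$. For $s\ge-1$ define
\begin{equation}\label{eq:coords}
(t,x)=\ell(s)\,\big(\tau(s,y),\,y\big),\qquad \ell=e^{-\max(s,0)},\qquad
\tau=\begin{cases}s+(1+s)h(y),&s\le0,\\ h(y),&s\ge0.\end{cases}
\end{equation}
We use this map only where $\tau\le3$. It sends $\{\tau\le0\}$ bijectively onto $([-1,0]\times\T^3_L)\setminus\{(0,0)\}$. In the part $s\ge0$ of that set, $\ell$ is comparable to $|t|+|x|$. With $\iota=\one_{s>0}$, the chain rule gives
\begin{equation}\label{eq:chain}
\p_s+b^\circ\cdot\nabla_y=\frac{\ell\alpha^\circ}{\varpi}(\p_t+v\cdot\nabla_x),
\end{equation}
where
\[
\varpi=1-v\cdot\nabla_y\tau,\qquad \alpha^\circ=\p_s\tau+\iota\,(y\cdot\nabla_y\tau-\tau),\qquad b^\circ=\iota y+\frac{\alpha^\circ v}{\varpi}.
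\]
The function $\varpi$ is bounded above and below by positive constants, and so is $\alpha^\circ$ on $\{\tau\leq3\}$.

\textbf{A periodic background.} Take Euler data at $t=-1$ that equal $(\bar T,\bar u)$ for $L/8\le|x|\le L/2$, and equal the state at rest with temperature $L^{-\beta}$ for $|x|\le L/16$ and $|x|\geq3L/4$. After rescaling by $L$, we can arrange that they are bounded in every $C^n$, with temperature bounded below, uniformly in $L$. The system \eqref{eq:Euler} is symmetrizable hyperbolic \cite{MU}. So for large $L$ the solution is smooth for $-1\le t\le4$, and it equals $(\bar T,\bar u)$ near $|x|=L/4$. We replace it by $(\bar T,\bar u)$ for $|x|\le L/4$ and call the result $(T,u)$. This is a smooth solution of \eqref{eq:Euler} on the image of $\{\tau\le3\}$.

\textbf{The truncated equation.} Set
\[
\eps=\eps_0\,\ell^{3\beta-1},\qquad \Theta=\Theta_0\,\ell^{-\beta},\qquad P^\nu=p^\nu/\Theta,\qquad \mu=m/\Theta .
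\]
Then $\mu\le\eps$, because $\beta<1/2$. We keep $p$ as the independent variable, so $\p_sP^\nu=-\iota\beta P^\nu$ and $\p_sv=0$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_i=\chi(\tau-i)$. As in \cite{CGSS}, we switch off the transport and add a large damping $\Lambda_0$ away from the region of interest:
\[
\Lambda=\Lambda_0(1-\chi_0),\qquad b=\chi_1b^\circ,\qquad \alpha=\chi_2\alpha^\circ+1-\chi_2,\qquad \vartheta=\chi_2\,\ell^{-\beta}\frac uT+(1-\chi_2)(1,0,0,0).
\]
Let $J=\exp(\vartheta_\nu P^\nu)$, $S=-\chi_1(\p_s+b^\circ\cdot\nabla_y)J$ and $\mc Q=\Theta^{-3}\alpha\varpi^{-1}Q$. The \emph{truncated equation} on $[-1,\infty)\times\T^3_L$ is
\begin{equation}\label{eq:trunc}
(\p_s+b\cdot\nabla_y+\Lambda)f=\eps^{-1}\big(\mc Q(J,f)+\mc Q(f,J)+\mc Q(f,f)\big)+S .
\end{equation}
Since $Q(J,J)=0$, it follows from \eqref{eq:chain} that on $\{\tau\le0\}$ this is exactly \eqref{eq:RB} for
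\begin{equation}\label{eq:F}
F=\eps_0^{-1}\Theta_0^{-3}(J+f).
\end{equation}

\textbf{The macroscopic operator.} Let $H=L^2(dp)$ and
\[
w=\Theta^{3/2}\varpi^{-1/2}J^{1/2},\qquad \psi_J=J/w,\qquad V=(\p_s+b\cdot\nabla_y)\log w .
\]
Let $\tilde E:\R^5\to H$ have the columns $\psi_J$ and $\psi_JP^\nu$. The Gram matrix $\tilde E^*\tilde E$ is uniformly positive for $\mu\in[0,1]$. Hence $E=\tilde E(\tilde E^*\tilde E)^{-1/2}$ is an isometry. We put $\Pi=EE^*$ and $\Pi^\perp=1-\Pi$. For $W:\T^3_L\to\R^5$ define
\[
\mc L_\mu W=-M^j\p_jW-M^0W-\Lambda W,\qquad M^j=E^*b^jE,\qquad M^0=E^*(\p_sE+b\cdot\nabla_yE+VE).
\]
The matrices $M^1,M^2,M^3$ are symmetric.

All these coefficients are built from integrals against $J\,dP$ of polynomials in $P^\nu$ whose coefficients are smooth in $(y,v)$. Moreover $|P^0-|P||\le\mu$ and $|v-P/|P||\le\mu/|P|$. So the coefficients differ by $O(\mu)$, in every $C^n_y$, from their values at $\mu=0$. We write $\mc L(s)$ for the operator with $\mu=0$. It does not depend on $\eps_0$. For $s>0$ it does not depend on $s$ either, and we call it $\mc L$.

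The same argument applies to $\tilde E^*(S/w)=\int(1,P^\nu)\varpi S\,dP$. This vanishes for $\mu=0$, by \eqref{eq:chain} and \eqref{eq:Euler}. Therefore
\begin{equation}\label{eq:consistency}
\|\Pi(S/w)\|_{H^n_y(H)}\les_n\eps .
\end{equation}

The linear theory is summarized in the next statement. Let $\mc S$ be the propagator of $\p_sW=\mc L(s)W$ from $s=-1$ to $s=0$.

\begin{proposition}\label{prop:linear}
For $k$ large and then $\Lambda_0$ large, there exist $\theta\in(\frac23,\frac34)$, $\eta_0>0$ and a splitting $H^{k-2}(\T^3_L;\R^5)=V_\sta\oplus V_\uns$ into closed subspaces invariant under $e^{s\mc L}$, with the following properties. The space $V_\uns$ is finite dimensional. With $\lambda_*=\theta(3\beta-1)$ and a suitable inner product on $V_\uns$,
\begin{equation}\label{eq:dichotomy}
\|e^{s\mc L}W\|_{H^{k-2}}\les e^{-(\lambda_*+\eta_0)s}\|W\|_{H^{k-2}}\quad(W\in V_\sta),\qquad
\langle(\mc L+\lambda_*)z,z\rangle\ge\eta_0|z|^2\quad(z\in V_\uns).
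\end{equation}
There is a linear map $\mc I:V_\uns\to C_c^\infty(\{|y|<L/2\};\R^5)$ such that $\mc P_\uns\mc S\mc I$ is the identity, where $\mc P_\uns$ is the projection onto $V_\uns$ along $V_\sta$.
\end{proposition}

We will solve \eqref{eq:trunc} with $f$ of size $\eps^\theta$. The inequality $\theta>1/2$ makes the quadratic term harmless despite the factor $\eps^{-1}$. The inequality $\theta<1$ makes the viscous and mass corrections, which have size $\eps$, perturbative. The component in $V_\uns$ is controlled by Brouwer's theorem, as in \cite{MRRS,BCG,CGSS}.

\subsection{Organization of the paper}

Section \ref{sec:linear} proves Proposition \ref{prop:linear} and the coercivity of the collision terms. Section \ref{sec:nonlinear} contains the bootstrap, the topological argument and the proofs of the theorems. The Appendix proves Proposition \ref{prop:profile} and two lemmas on the collision operator.

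\subsection{Notation}

We write $\|\cdot\|_n$ for the $H^n(\T^3_L)$ norm of functions with values in $\R^5$ or in $H$. The constants $c,C$ and those implied by $\les$ never depend on $s$, on $\eps_0$, or on the bootstrap constant $K$ of Section \ref{sec:nonlinear}. A family of vectors or operators is \emph{regular} if it is smooth in $(s,y)$ for $s\le0$ and for $s\ge0$, with every derivative bounded uniformly in $s$, $y$ and $\eps_0$. Multiplication by $b$, $\varpi^{\pm1/2}$, $\alpha$ or $\Lambda$ is regular. So are $\psi_J$, $E$ and $S/w$, whose derivatives are bounded pointwise by $C\Theta^{-3/2}e^{-cP^0}$. The function $V$ and its derivatives are $O(1+P^0)$.

\section{Study of the linearized operator}\label{sec:linear}

\subsection{Dissipativity}

In this subsection $s>0$ and $\mu=0$. Let $\gamma$ be a Riemannian metric on $\T^3_L$. Let $\nabla$ denote its Levi-Civita connection, coupled with a metric connection on the bundle $\T^3_L\times\R^5$. For a smooth weight $\phi>0$ and a covector $Y$ with values in $\R^5$, put
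\[
\mf q(Y)=\langle(\nabla^iM^j)Y_j,Y_i\rangle-\p_j(\log\phi)\,\langle M^jY_i,Y^i\rangle .
\]

\begin{lemma}[Repulsivity]\label{lem:repulsive}
One can choose $\gamma$, $\nabla$ and $\phi$ so that $\mf q(Y)\ge c|Y|^2$ on $\{h\le1\}$.
\end{lemma}

\begin{proof}
On $\{h\le1\}$ we have $b=b^\circ$, and $J$ is the J\"uttner distribution of the profile. Write $P^\nu=\mf e\,(\bar u+\omega)^\nu$, where $\omega$ is a unit vector orthogonal to $\bar u$. Then $J=e^{-\mf e/\bar T}$, with $\bar T$ evaluated at $(h(y),y)$. The invariant measure $dP/P^0$ equals $\mf e\,d\mf e\,d\omega$.

Give the span of $1,P^\nu$ the inner product of $L^2(J\mf e^2d\mf e\,d\omega)$. An orthonormal basis consists of a multiple $e_0$ of $\mf e$, the three functions $\sqrt3\,\omega^ie_0$, and one more affine function of $\mf e$. In this basis, multiplication by $\omega^j$ followed by orthogonal projection is the map
\begin{equation}\label{eq:Bj}
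\mathsf B^j(W_0,U^i,W_4)=\tfrac1{\sqrt3}\,(U^j,\ \delta^{ij}W_0,\ 0).
\end{equation}
Since $|\omega|=1$, the Cauchy--Schwarz inequality gives $|\mathsf B^jY_j|\le|Y|$.

\textbf{Inside the sonic sphere.} On the cap \eqref{eq:cap} let $\gamma$ be the metric induced by \eqref{eq:Milne}:
\[
\gamma=\frac{d\rho^2}{\cosh^2\Psi}+\sinh^2\!\rho\;d\Omega^2 .
\]
The cap is orthogonal to $\bar u$, so $\varpi P^0=\mf e/\bar u^0$. Thus $\varpi J\,dP$ is a $y$-dependent multiple of $J\mf e^2d\mf e\,d\omega$. The basis above therefore identifies $\R^5$ isometrically with $\R\oplus T_y\T^3_L\oplus\R$. We use the Levi-Civita connection on this sum, for which $\mathsf B$ is parallel. We extend $\gamma$ and the connection from a neighborhood of $\{|y|\le R_s\}$ to the torus by a partition of unity.

Here $s=\varsigma-\varsigma_0-\int_0^\rho\tanh\Psi$, and $y$ depends only on $\rho$ and the angles. We have $b^j=P^\nu\p_\nu y^j/P^\nu\p_\nu s$, and $(\cosh\Psi\,\p_\varsigma+\sinh\Psi\,\p_\rho)s=1/\cosh\Psi$. Viewing $\omega$ as a $\gamma$-unit tangent vector, we get $b=\mathsf u+N\omega$ and
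\[
M^j=\mathsf u^j+N\mathsf B^j,\qquad \mathsf u=\sinh\Psi\cosh\Psi\,\p_\rho,\qquad N=\cosh\Psi .
\]
The unit radial vector is $\cosh\Psi\,\p_\rho$. So $\nabla\mathsf u$ is symmetric, with radial eigenvalue $\Psi'\cosh^2\Psi$ and angular eigenvalue $\sinh\Psi\cosh\Psi\coth\rho$. Also $|\nabla N|=\Psi'\sinh\Psi\cosh\Psi$. The term containing $\nabla N$ is at most $|\nabla N||Y|^2$ in absolute value. Hence
\[
\langle(\nabla^iM^j)Y_j,Y_i\rangle\ge\cosh\Psi\;\min\Big\{\Psi'e^{-\Psi},\ \sinh\Psi\,(\coth\rho-\Psi')\Big\}\,|Y|^2 .
\]
These are the radial and angular repulsivity conditions. By \eqref{eq:profile_prop} both entries are positive on $[0,\rho_1]$; at $\rho=0$ they equal $\Psi'(0)$. So the first term of $\mf q$ is positive definite on a neighborhood of $\{|y|\le R_s\}$.

\textbf{Outside the sonic sphere.} We claim that $M^j\p_j|y|$ is positive definite when $|y|>R_s$ and $h\le1$. As a covector on spacetime, $d|y|$ is a positive multiple of $\mf n=d(t/r)$. By \eqref{eq:chain}, the claim says that the quadratic form
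\[
\varphi\mapsto\int\mf n(\bar u+\omega)\,\varphi^2\,J\mf e^2\,d\mf e\,d\omega
\]
is positive on the span of $1,P^\nu$. By \eqref{eq:Bj}, its extreme eigenvalues are $\mf n(\bar u\pm e_r/\sqrt3)$, where $e_r$ is the radial unit vector orthogonal to $\bar u$. So we need $t/r$ to increase along both radial sound rays. For $|t|\le r$ it increases along every future directed timelike vector. For $t<-r$ the condition is $\sinh\Psi\pm\cosh\Psi/\sqrt3>0$, which holds by \eqref{eq:profile_prop}. This proves the claim.

Take $\phi=\exp(-C_0\Phi(|y|))$, where $\Phi$ is smooth, $\Phi=0$ on $[0,R_s]$, $\Phi'>0$ on $(R_s,R_1]$, and $\Phi$ is constant beyond $2R_1$. On $\{h\le1\}$ the second term of $\mf q$ is then nonnegative. For large $C_0$ it dominates the first term outside the neighborhood found above.
\end{proof}

Integrals in $y$ are now taken with the volume form of $\gamma$. The norm
\[
\|W\|_{X^n}^2=\int\phi^{2n}|\nabla^nW|^2+\int|W|^2
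\]
is equivalent to $\|W\|_n$.

\begin{lemma}\label{lem:diss}
For $n$ large, and $\Lambda_0$ large depending on $n$, every smooth $W$ satisfies
\begin{equation}\label{eq:diss}
\langle\mc LW,W\rangle_{X^n}\le-\|W\|_{X^n}^2+C\|W\|_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\mc L=-M^j\nabla_j-\tilde M^0-\Lambda$, where $\tilde M^0$ is independent of $n$ and $\Lambda_0$. Interchanging two covariant derivatives produces terms with at least two fewer derivatives. Hence, up to terms with at most $n-1$ derivatives of $W$,
\[
-\nabla_{i_1\dots i_n}\mc LW=(M^j\nabla_j+\tilde M^0+\Lambda)\nabla_{i_1\dots i_n}W+\sum_{l=1}^n(\nabla_{i_l}M^j)\,\nabla_j\nabla_{i_1\dots\widehat{i_l}\dots i_n}W .
\]
Pair this with $\phi^{2n}\nabla^nW$ and integrate the first term by parts. The derivative of $\phi^{2n}$ and the sum over $l$ combine into $n\,\mf q$, acting on the first index of $\nabla^nW$. This gives
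\[
\int\phi^{2n}\langle\nabla^n\mc LW,\nabla^nW\rangle\le\int\phi^{2n}\Big((C_1-\Lambda)|\nabla^nW|^2-n\,\mf q(\nabla^nW)\Big)+C_{n,\Lambda_0}\|W\|_{n-1}\|W\|_n ,
\]
with $C_1$ independent of $n$ and $\Lambda_0$. By Lemma \ref{lem:repulsive}, for large $n$ the bracket is at most $-2|\nabla^nW|^2$ on $\{h\le1\}$. On $\{h\ge1\}$ we have $\Lambda=\Lambda_0$, and the same bound holds for large $\Lambda_0$. Interpolating $\|W\|_{n-1}$ between $\|W\|_n$ and $\|W\|_0$ gives \eqref{eq:diss}.
\end{proof}

\subsection{The spaces $V_\sta$ and $V_\uns$}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Fix $k\ge6$ and $\Lambda_0\ge\sup|M^0|+2$ so that \eqref{eq:diss} holds for $n=k$ and $n=k-2$. Since $\mc L$ is symmetric hyperbolic, it generates a strongly continuous group on $H^{k-2}$, and smooth functions form a core. Define $\mc K$ by $\langle\mc KW,W'\rangle_{X^{k-2}}=C\langle W,W'\rangle_{L^2}$. It is compact, and \eqref{eq:diss} gives $\|e^{s(\mc L-\mc K)}\|\le e^{-s}$.

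We use two standard facts \cite[Sections IV.2 and V.3]{EN}. First, a compact perturbation of the generator does not change the essential growth bound, which is therefore at most $-1$. Second, to the right of any vertical line lying above that bound, the spectrum consists of finitely many eigenvalues of finite algebraic multiplicity. If the line avoids the spectrum, the growth bound on the complementary spectral subspace lies strictly to its left.

We have $\lambda_*<\frac38$ for every $\theta\in(\frac23,\frac34)$. Choose $\theta$ so that the line $\Re\lambda=-\lambda_*$ avoids the spectrum. Let $V_\uns$ be the real spectral subspace of the eigenvalues to its right. This gives the first bound in \eqref{eq:dichotomy}. The second holds for the inner product $\int_0^\infty\langle e^{-s(\mc L+\lambda_*)}z,e^{-s(\mc L+\lambda_*)}z'\rangle_{L^2}\,ds$.

By density, each $z\in V_\uns$ equals $\mc P_\uns W$ for a smooth $W$. On functions supported in $\{h\ge2\}$, the group acts as multiplication by $e^{-s(M^0+\Lambda_0)}$. Such functions decay faster than $e^{-s}$, so they lie in $V_\sta$. Hence $z=\mc P_\uns(\chi_2W)$. We define $\mc Iz=\mc S^{-1}(\chi_2W)$ for $z$ in a basis. For $s<0$ the propagation speed is at most $\sup|b|$, which is bounded in terms of $h$ alone. So $\mc Iz$ is supported in $\{|y|<L/2\}$ when $L$ is large.
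\end{proof}

\subsection{Coercivity of the collision terms}

Fix $c_\flat>0$ with $J\le e^{-8c_\flat P^0}$, and let $w_\flat=\Theta^{3/2}\varpi^{-1/2}e^{-c_\flat P^0}$. Define
\[
\Gamma(\varphi,\psi)=w^{-1}\mc Q(w\varphi,w\psi),\qquad \Gamma_\flat(\varphi,\psi)=w_\flat^{-1}\mc Q(w_\flat\varphi,w_\flat\psi),
\]
\[
\sL=\Gamma(\psi_J,\cdot)+\Gamma(\cdot,\psi_J),\qquad -\nu+\sK_\flat=\Gamma_\flat(J/w_\flat,\cdot)+\Gamma_\flat(\cdot,J/w_\flat),
\]
where $\nu=\Theta^{-3}\alpha\varpi^{-1}\iint BJ(q)\,d\omega\,dq$. For functions with values in $H$ let
\[
\|g\|_{Y^n}^2=\int\phi^{2n}\|\nabla^ng\|_H^2+\kappa\int\|g\|_H^2 .
\]

\begin{lemma}\label{lem:coercive}
The families $\Gamma$, $\Gamma_\flat$, $\sL$, $\nu$ and $\sK_\flat$ are regular, and $\Pi\Gamma(\psi,\psi)=0$. The operator $\sL$ is self-adjoint, with $\sL\Pi=0$ and $\sL\le-c\,\Pi^\perp$. For $\kappa$ large and then $P_*$ large,
\begin{align}
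\langle\sL g,g\rangle_{Y^n}&\le-c\|g\|_{Y^n}^2\qquad\text{if }\Pi g=0\text{ and }n\in\{k-1,k\},\label{eq:coer1}\\
\langle(-\nu+\one_{|P|>P_*}\sK_\flat)\zeta,\zeta\rangle_{Y^k}&\le-c\|\zeta\|_{Y^k}^2 .\label{eq:coer2}
\end{align}
\end{lemma}

\begin{proof}
Since $J(p')J(q')=J(p)J(q)$, we have in the notation \eqref{eq:GammaPhi}
\[
\Gamma(\varphi,\psi)=\alpha\varpi^{-1/2}\,\Gamma[\Theta^{-3/2}J^{1/2}](\varpi^{-1/2}\varphi,\varpi^{-1/2}\psi).
\]
The same formula holds for $\Gamma_\flat$, with $e^{-c_\flat P^0}$ in place of $J^{1/2}$. Regularity follows from Lemma \ref{lem:kernel}(i). The identity $\Pi\Gamma(\psi,\psi)=0$ expresses the conservation laws.

The dilation $p=\Theta P$ turns the mass $m$ into $\mu\le1$ and preserves the bounds on $\sigma$. It turns $\sL$ into $\alpha\varpi^{-1/2}\sL_J\varpi^{-1/2}$, with $\sL_J$ as in Lemma \ref{lem:gap}. That lemma gives the pointwise statements on $\sL$, and $\nu\ge c$.

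If $\Pi g=0$, then $\Pi\nabla^ng$ contains at most $n-1$ derivatives of $g$. So does $[\nabla^n,\sL]g$. Hence
\[
\int\phi^{2n}\langle\nabla^n\sL g,\nabla^ng\rangle_H\le-c\|g\|_n^2+C\|g\|_{n-1}\|g\|_n\le-\tfrac c2\|g\|_n^2+C\|g\|_0^2 .
\]
Adding $\kappa\int\langle\sL g,g\rangle_H\le-c\kappa\|g\|_0^2$ gives \eqref{eq:coer1}. The same argument applies to $-\nu$, with no constraint on $\zeta$.

In the rescaled variables, the gain part of $\sK_\flat$ carries the factor $e^{c_\flat(p^0-p'^0)}J(q')=e^{c_\flat(q'^0-q^0)}J(q')$, or the same factor with $p',q'$ exchanged. This factor and its $y$-derivatives are $O(e^{-c_\flat(q^0+q'^0)})$. The kernel of the remaining part decays exponentially in both variables. By Lemma \ref{lem:kernel}(ii)--(iii), the norm of $\one_{|P|>P_*}\sK_\flat$ on $H^k_y(H)$ tends to $0$ as $P_*\to\infty$. This gives \eqref{eq:coer2}.
\end{proof}

\section{Nonlinear Stability}\label{sec:nonlinear}

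\subsection{Agreement of equations}

\begin{lemma}\label{lem:local}
Let $F_{\rm in}>0$ belong to $\mc X^n_c$ for all $n$. Then \eqref{eq:RB} has a local solution, which stays smooth and positive as long as it is bounded in $\mc X^0_c$. Mild solutions with $\int\sup_{t,x}|F|\,dp<\infty$ are unique in each backward light cone.

Suppose also that $m>0$, that $\sigma$ is continuous, and that $e^{cp^0}F_{\rm in}$ and its $x$-derivatives are bounded and continuous. Then the last property holds for $F$ on compact time intervals.
\end{lemma}

\begin{proof}
The gain and loss terms are positive bilinear maps. They are bounded on $L^1(dp)$ because $B$ is bounded, and on $L^2(e^{2cp^0}dp)$ by Lemma \ref{lem:kernel}(i). The product rule in $C^n_b$ then gives
\[
\|Q(F,F)\|_{\mc X^n_c}\les\|F\|_{\mc X^0_c}\|F\|_{\mc X^n_c}.
\]
Free transport preserves these norms and has speed at most $1$. Picard iteration and Gr\"onwall's inequality give existence, persistence of regularity and uniqueness. For positivity, add $CF$ to both sides before iterating, with $C$ larger than the loss rate.

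If $m>0$, the kernel in \eqref{eq:kernel0} is bounded in $L^2(dp')$, uniformly in $p$. Hence
\[
\sup_pe^{cp^0}\|Q(F,F)\|_{C^n_b}\les\|F\|_{\mc X^n_c}\,\sup_pe^{cp^0}\|F\|_{C^n_b},
\]
and the pointwise bounds persist. If $\sigma$ is continuous, the iterates are continuous by dominated convergence.
\end{proof}

\begin{lemma}\label{lem:agree}
Let $f$ solve \eqref{eq:trunc} for all $s\ge-1$. Suppose that on each bounded interval it is continuous with values in $H^k_y(L^2(e^{2cp^0}dp))$ for some $c>0$. Suppose that \eqref{eq:F} is initially positive and in every $\mc X^n_c$. Then \eqref{eq:F} is a smooth positive solution of \eqref{eq:RB} on $[-1,0)$.
\end{lemma}

\begin{proof}
For $t_1<0$, the slab $[-1,t_1]\times\T^3_L$ corresponds to a part of $\{\tau\le0\}$ in which $s$ is bounded. By \eqref{eq:trunc}, $\p_sf$ is bounded in $H^{k-1}_y(L^2(e^{2cp^0}dp))$ for bounded $s$. Sobolev embedding in $(s,y)$, for each fixed $p$, gives $\int e^{2cp^0}\sup_{s,y}|f|^2dp<\infty$. So $F$ is a mild solution on the slab, bounded in $\mc X^0_c$ for small $c$. Now apply Lemma \ref{lem:local}.
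\end{proof}

\subsection{Bootstrap of bounds}

The potential $V$ is unbounded in $P$, so we split it as $V_<=V\one_{|P|\le\eps^{-1/2}}$ and $V_>=V-V_<$. Put $\mf r=w/w_\flat$ and $V_\flat=(\p_s+b\cdot\nabla_y)\log w_\flat$. The ratio $\mf r$ and its derivatives decay exponentially in $P^0$. The function $V_\flat$ is the sum of a regular multiplier and of $\iota c_\flat\beta P^0$, which is nonnegative and independent of $y$.

Let $\mc D=\p_s+b\cdot\nabla_y+\Lambda$. Then $f=w\psi+w_\flat\zeta$ solves \eqref{eq:trunc} provided that
\begin{align}
(\mc D+V_<)\psi&=\eps^{-1}\big(\sL\psi+\Gamma(\psi,\psi)+\mf r^{-1}\one_{|P|\le P_*}\sK_\flat\zeta\big)+S/w,\label{eq:psi}\\
(\mc D+V_\flat)\zeta&=\eps^{-1}\big(-\nu\zeta+\one_{|P|>P_*}\sK_\flat\zeta+\Gamma_\flat(\zeta,\zeta+\mf r\psi)+\Gamma_\flat(\mf r\psi,\zeta)\big)-\mf rV_>\psi .\label{eq:zeta}
\end{align}
The left-hand sides are solved along characteristics for each $p$, and their forward propagators are bounded on $H^n_y(H)$. On bounded $s$-intervals the right-hand sides are locally Lipschitz in that space, for $n\ge2$. So the system is locally well posed, depends continuously on the data, and can be continued while $\|\psi\|_k+\|\zeta\|_k$ stays bounded. Smoothness in $y$ persists, which justifies the energy estimates below.

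We subtract the first Chapman--Enskog correction
\[
g_1=-(\sL-\Pi)^{-1}\Pi^\perp(S/w),\qquad\text{so that}\qquad \sL g_1=-\Pi^\perp(S/w).
\]
It is regular by Lemma \ref{lem:coercive}. It is also continuous at $s=0$. Indeed, by \eqref{eq:chain}, $\sL$ and $S$ jump there only through their common factor $\alpha$. The isometry $E$ is continuous at $s=0$ as well. We write
\[
\psi=\eps g_1+EW+g,\qquad \Pi g=0,
\]
and define
\[
\mc E=\|W\|_{X^k}^2+\|g\|_{Y^k}^2,\qquad \delta=\eps^\theta,\qquad \delta_0=\eps_0^\theta,\qquad z=\delta^{-1}\mc P_\uns W .
\]
For $s\ge0$ we have $\delta=\delta_0e^{-\lambda_*s}$.

The data depend on a parameter $z_0\in V_\uns$ with $|z_0|\le2$. At $s=-1$ we take
\begin{equation}\label{eq:data}
\zeta=0,\qquad \psi=\psi_J\Big(\exp\big(\delta_0\,\psi_J^{-1}E\mc Iz_0\big)-1\Big).
\end{equation}
The function $\psi_J^{-1}E\mc Iz_0$ is affine in $P^\nu$, with smooth bounded coefficients. So for small $\eps_0$, $J+f$ is a local J\"uttner distribution with smooth parameters. By Taylor's formula and $\delta_0^2\le\eps_0$,
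\begin{equation}\label{eq:data2}
\|W(-1)-\delta_0\mc Iz_0\|_k+\|g(-1)\|_k\les\eps_0 .
\end{equation}

\begin{proposition}\label{prop:bootstrap}
There is $K>0$ such that the following holds for small $\eps_0$. Suppose that the solution with data \eqref{eq:data} exists on $[-1,s_1]$ and that $|z(s)|\le3$ whenever $0\le s\le s_1$. Then on $[-1,s_1]$,
\begin{equation}\label{eq:boot}
\mc E\le K^2\delta^2,\qquad \|\zeta\|_{Y^k}\le\eps^3,
\end{equation}
and
\begin{equation}\label{eq:Wlow}
\|\p_sW-\mc L(s)W\|_{k-2}\les\eps .
\end{equation}
\end{proposition}

The proof occupies the next two subsections. By continuity we may assume \eqref{eq:boot} with both right-hand sides doubled. In particular $\|\psi\|_k\les K\delta$. We choose $\eps_0$ after $K$.

\subsection{Propagation of lower order estimates}

\textbf{The tail.} Pair \eqref{eq:zeta} with $\zeta$ in $Y^k$. The unbounded part of $V_\flat$ has a good sign, and $\|\mf rV_>\psi\|_k\les e^{-c/\sqrt\eps}\|\psi\|_k$. By \eqref{eq:coer2},
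\[
\frac12\frac d{ds}\|\zeta\|_{Y^k}^2\le\Big(C-\frac{c-C(\|\psi\|_k+\|\zeta\|_k)}\eps\Big)\|\zeta\|_{Y^k}^2+\eps^3\|\zeta\|_{Y^k}.
\]
Since $|\p_s\eps|\le\eps$ and $\zeta(-1)=0$, we get $\|\zeta\|_{Y^k}\les\eps^4$. This proves the second bound in \eqref{eq:boot}.

\textbf{The equations for $W$ and $g$.} From \eqref{eq:psi},
\begin{equation}\label{eq:phi}
(\mc D+V_<)(EW+g)=\eps^{-1}\sL g+\mc N+\mc R,
\end{equation}
where
\begin{align*}
\mc N&=\eps^{-1}\Gamma(\psi,\psi)-\eps\Pi^\perp V_<g_1,\\
\mc R&=\Pi(S/w)+\eps^{-1}\mf r^{-1}\one_{|P|\le P_*}\sK_\flat\zeta-\mc D(\eps g_1)-\eps\Pi V_<g_1 .
\end{align*}
On $H^n_y(H)$, multiplication by $V_<$ has norm $O(\eps^{-1/2})$. Since $E$ decays exponentially, $E^*V_<$ has norm $O(1)$ and $E^*V_>$ has norm $O(\eps)$. Together with \eqref{eq:consistency}, this gives
\[
\Pi\mc N=0,\qquad \|\mc N\|_k\les K^2\eps^{-1}\delta^2+\eps^{1/2},\qquad \|\mc R\|_k\les\eps .
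\]

Apply $E^*$ and $\Pi^\perp$ to \eqref{eq:phi}. Differentiating $\Pi g=0$ shows that $\Pi\p_sg$ and $\Pi\p_jg$ are terms of order zero in $g$. We obtain
\begin{align}
\p_sW&=\mc L_\mu W-E^*b^j\Pi^\perp\nabla_jg+\mc R_W,\label{eq:W}\\
\p_sg&=\eps^{-1}\sL g-\Pi^\perp b^jE\,\nabla_jW-\Pi^\perp b^j\Pi^\perp\nabla_jg+\mc R_g,\label{eq:g}
\end{align}
where, for $n\le k$,
\begin{equation}\label{eq:rem}
\|\mc R_W\|_n\les\|g\|_n+\eps,\qquad \|\mc R_g\|_n\les\|W\|_n+\eps^{-1/2}\|g\|_n+K^2\eps^{-1}\delta^2+\eps^{1/2}.
\end{equation}

\begin{lemma}\label{lem:low}
The bound \eqref{eq:Wlow} holds, and $\|W\|_{k-2}\les\delta$.
\end{lemma}

\begin{proof}
Pair \eqref{eq:g} with $g$ in $Y^{k-1}$. The operators $\Pi^\perp b^j\Pi^\perp$ are symmetric, so that term contributes $O(\|g\|_{k-1}^2)$ after integration by parts. The quantity $\|W\|_k+K^2\eps^{-1}\delta^2+\eps^{1/2}$ tends to $0$ with $\eps_0$. By \eqref{eq:coer1},
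\[
\frac12\frac d{ds}\|g\|_{Y^{k-1}}^2\le-\frac c{2\eps}\|g\|_{Y^{k-1}}^2+\|g\|_{Y^{k-1}} .
\]
With \eqref{eq:data2} this gives $\|g\|_{k-1}\les\eps$. Now \eqref{eq:Wlow} follows from \eqref{eq:W}, because $\mc L_\mu-\mc L(s)$ has coefficients of size $O(\eps)$.

On $[-1,0]$, Duhamel's formula gives $\|W\|_{k-2}\les\delta_0$. If $s_1\ge0$ it also gives
\begin{equation}\label{eq:W0}
\|W(0)-\delta_0\mc S\mc Iz_0\|_{k-2}\les\eps_0 .
\end{equation}
For $s\ge0$, by \eqref{eq:dichotomy},
\[
\|(1-\mc P_\uns)W(s)\|_{k-2}\les e^{-(\lambda_*+\eta_0)s}\delta_0+\int_0^se^{-(\lambda_*+\eta_0)(s-s')}\eps(s')\,ds'\les\delta(s).
\]
The unstable part is $O(\delta)$ by hypothesis.
\end{proof}

\subsection{Energy estimate for higher order bounds}

The first order terms of \eqref{eq:W}--\eqref{eq:g}, other than $\mc L_\mu W$, have the form $-\mc C^j\nabla_j(W,g)$ with
\[
\mc C^j=\begin{pmatrix}0&E^*b^j\Pi^\perp\\ \Pi^\perp b^jE&\Pi^\perp b^j\Pi^\perp\end{pmatrix}\qquad\text{on }\R^5\oplus H .
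\]
These operators are regular and symmetric. The top order parts of the $X^k$ and $Y^k$ norms use the same metric and the same weight. So one integration by parts removes the terms with $k+1$ derivatives. The connection is block diagonal, so all covariant derivatives of $\mc C^j$ have a zero upper left block. Every remaining term therefore contains $g$, and the total is $O(\|g\|_k\mc E^{1/2})$.

The operator $\mc L_\mu-\mc L(s)$ has a symmetric principal part, so it contributes $O(\eps\mc E)$. Using \eqref{eq:coer1} and \eqref{eq:rem},
\[
\frac12\frac{d\mc E}{ds}\le\langle\mc L(s)W,W\rangle_{X^k}-\frac c\eps\|g\|_{Y^k}^2+C\|g\|_k\Big(K\delta+\eps^{-1/2}\|g\|_k+K^2\eps^{-1}\delta^2+\eps^{1/2}\Big)+CK\eps\delta .
\]
By Young's inequality,
\[
\frac12\frac{d\mc E}{ds}\le\langle\mc L(s)W,W\rangle_{X^k}-\frac c{2\eps}\|g\|_{Y^k}^2+C\delta^2\Big(K^2\eps+K^4\eps^{2\theta-1}+\eps^{2-2\theta}+K\eps^{1-\theta}\Big).
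\]
The last term is at most $\delta^2$ for small $\eps_0$.

For $s<0$ we have $\langle\mc L(s)W,W\rangle_{X^k}\le C\mc E$. Gr\"onwall's inequality and \eqref{eq:data2} give $\mc E\les\delta_0^2$ there. For $s>0$, Lemmas \ref{lem:diss} and \ref{lem:low} give
\[
\frac{d\mc E}{ds}\le-2\mc E+C\delta^2 .
\]
Since $\lambda_*<1$, we conclude that $\mc E\le C_2\delta^2$, with $C_2$ independent of $K$. Taking $K^2>C_2$ completes the proof of Proposition \ref{prop:bootstrap}.

\subsection{Topological argument for the unstable modes}

\begin{proposition}\label{prop:top}
For small $\eps_0$ there is $z_0$ with $|z_0|\le2$ such that the solution exists for all $s\ge-1$ and satisfies \eqref{eq:boot}.
\end{proposition}

\begin{proof}
The hypothesis on $z$ in Proposition \ref{prop:bootstrap} plays no role for $s\le0$. So every solution reaches $s=0$, and \eqref{eq:W0} gives
\begin{equation}\label{eq:z0}
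|z(0)-z_0|\les\eps_0^{1/4}.
\end{equation}
After that, the solution continues as long as $|z|<3$. Let $s_*(z_0)=\inf\{s\ge0:|z(s)|\ge1\}$. It suffices to find $z_0$ with $s_*=\infty$. Suppose there is none.

By \eqref{eq:Wlow}, $\p_sz=(\mc L+\lambda_*)z+O(\eps^{1/4})$. By \eqref{eq:dichotomy}, $\p_s|z|^2\ge\eta_0$ whenever $|z|=1$. Hence $s_*$ is continuous, and $z_0\mapsto z(s_*)/|z(s_*)|$ maps the ball $\{|z_0|\le2\}$ continuously to the unit sphere. On the boundary of the ball, \eqref{eq:z0} shows that $s_*=0$ and that the map is homotopic to $z_0\mapsto z_0/2$. This contradicts Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:periodic} and \ref{th:euclidean}]
Take the solution of Proposition \ref{prop:top}. By Lemma \ref{lem:agree}, \eqref{eq:F} is a smooth positive solution of \eqref{eq:RB} on $[-1,0)$. Its datum is a local J\"uttner distribution. By \eqref{eq:boot}, Sobolev embedding and the Cauchy--Schwarz inequality,
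\[
\sup_y\int|f|\,dP\les\|\psi\|_k+\|\zeta\|_k\les K\eps^{2/3}.
\]
In particular the density is bounded where $s$ is bounded, that is, away from the origin.

For $s\ge0$ and $h\le0$ we have $J=\exp\big(\bar u_\nu p^\nu/(\Theta_0\bar T(t,x))\big)$. This differs from its massless version by $O(\mu)$ in $L^1(dP)$. Therefore
\[
\int(J+f)\,dp=8\pi\Theta_0^3\,\bar T^3\bar u^0\,\big(1+O(K\eps^{2/3})\big).
\]
Since $\eps$ is comparable to $\eps_0(|t|+|x|)^{3\beta-1}$, this is \eqref{eq:density}. The same bounds and the homogeneity of the profile give \eqref{eq:limit}. Theorem \ref{th:periodic} follows.

In the part $|x|\ge3L/4$ of the fundamental cube, $F_{\rm in}$ is a global J\"uttner distribution. By uniqueness in cones, $F$ equals it for $|x|\ge3L/4+1$. Extending $F$ by this equilibrium outside the cube proves Theorem \ref{th:euclidean}.
\end{proof}

\begin{remark}\label{rem:codim}
Propositions \ref{prop:bootstrap} and \ref{prop:top} use the data only through $\zeta(-1)=0$ and \eqref{eq:data2}. So we may add to $\psi(-1)$ any $\psi'$, smooth in $y$, with $\|\psi'\|_k\le\eps_0$, provided that the data remain positive. No symmetry is required of $\psi'$. For each such $\psi'$, some value of the finite dimensional parameter $z_0$ gives a periodic solution satisfying \eqref{eq:density} and \eqref{eq:limit}. We do not claim that an open set of data implodes.
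\end{remark}

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:profile}}

The symbols introduced in this subsection are local to it. Let $a=3(1-\beta)\in(\sqrt3,2)$, and put
\[
\xi=2-\cosh2\Psi,\qquad A=\sinh^22\Psi=(1-\xi)(3-\xi),\qquad \lambda=\Psi',\qquad Y=\xi\lambda=a-\sinh2\Psi\coth\rho .
\]
The center corresponds to $\xi=1$ and the sonic point to $\xi=0$. Let $\lambda_1<R\lambda_1$ be the roots of $6\lambda^2-4a\lambda+a^2-3$. Then $0<\lambda_1<a/3=(R+1)\lambda_1/2$, and
\[
R=\frac{2a+\sqrt{18-2a^2}}{2a-\sqrt{18-2a^2}}
\]
increases to $\infty$ as $a$ decreases to $\sqrt3$. We use $R$ as the parameter. Differentiating \eqref{eq:ODE} and eliminating $\coth\rho$ gives
\begin{equation}\label{eq:second}
-\xi\sqrt A\,\Psi''=\mc F:=A(1-\lambda^2)-(a-3\lambda)(a-\lambda)=6(\lambda-\lambda_1)(R\lambda_1-\lambda)+(A-3)(1-\lambda^2).
\end{equation}
Where $\lambda>0$ we may take $\xi$ as the variable, since $d\xi/d\rho=-2\sqrt A\,\lambda$. Then \eqref{eq:second} reads $2A\xi\lambda\lambda_\xi=\mc F$, or equivalently
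\begin{equation}\label{eq:Abel}
4aY=A\,(Y^2)_\xi+(4-\xi)Y^2+G,\qquad G=\xi(a^2-A).
\end{equation}

The solutions of \eqref{eq:Abel} are orbits of $\dot\xi=2AY$, $\dot Y=4aY-(4-\xi)Y^2-G$. The origin is a source with eigenvalues $6\lambda_1$ and $6R\lambda_1$, and the eigendirections have slopes $\lambda_1$ and $R\lambda_1$. Suppose $n<R<n+1$ for an integer $n$. By Poincar\'e's theorem \cite{IY}, the source is analytically linearizable, so its orbits other than the fast ones are $X_2=C|X_1|^R$ in analytic coordinates. Hence there is one analytic solution $Y^\an$ with slope $\lambda_1$. Every orbit reaching the origin, other than the fast ones, is $C^n$ up to $\xi=0$ and has the same $n$-jet there as $Y^\an$.

The point $(\xi_*,0)$, with $\xi_*=2-\sqrt{1+a^2}<0$, is a saddle, because $G(\xi_*)=0$ and $G'(\xi_*)<0$. Its stable manifold is an analytic graph $Y^{\rm s}$. The slope of $Y^{\rm s}$ at $\xi_*$ is negative and tends to $0$ as $R\to\infty$.

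\medskip\noindent\textbf{Part I. Taylor coefficients.} We expand $Y^\an$ at $\xi_0=0$ and $Y^{\rm s}$ at $\xi_0=\xi_*$, in both cases as $\sqrt3\,Y=\sum_{i\ge1}Z_i(\xi-\xi_0)^i$. Put
\[
\Omega_i=\sum_{l=1}^{i-1}Z_lZ_{i-l},\qquad \Sigma_i=\sum_{l=2}^{i-2}Z_lZ_{i-l},
\]
and let $G_i$ be the Taylor coefficients of $G$ at $\xi_0$. For $i\ge2$, \eqref{eq:Abel} gives $D_iZ_i=N_i$, where
\begin{align*}
D_i&=\frac{4a}{\sqrt3}-\frac23A(\xi_0)(i+1)Z_1,\\
N_i&=\frac{A(\xi_0)}3(i+1)\Sigma_{i+1}+\frac{(2\xi_0-4)i+4-\xi_0}3\,\Omega_i+\frac{i-2}3\,\Omega_{i-1}+G_i .
\end{align*}

\begin{lemma}\label{lem:positive}
For all large $R$, at both base points and for every $i\ge2$: if $D_l>0$ for $2\le l<i$, then $N_i>0$.
\end{lemma}

\begin{proof}
Below, $o(1)$ refers to $R\to\infty$ and is uniform in $i$. In this limit $\xi_0$ and $Z_1$ tend to $0$, and $G$ tends to $4\xi^2-\xi^3$. The limiting recursion is
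\[
4Z_i=(i+1)\Sigma_{i+1}-\tfrac43(i-1)\Sigma_i+\tfrac13(i-2)\Sigma_{i-1}+G_i .
\]
It yields
\[
(Z_2,\dots,Z_7)=\big(1,\tfrac34,\tfrac78,\tfrac{55}{32},\tfrac{119}{24},\tfrac{1151}{64}\big),\qquad (\Sigma_4,\dots,\Sigma_8)=\big(1,\tfrac32,\tfrac{37}{16},\tfrac{19}4,\tfrac{1273}{96}\big).
\]
For large $R$ this settles $i\le7$, and shows that $Z_{l+1}\ge\frac{16}9Z_l$ for $l=4,5,6$.

Let $i\ge8$, and assume that $Z_{l+1}\ge\frac{16}9Z_l$ for $4\le l\le i-2$. In each term of $\Sigma_i$, the larger index lies between $4$ and $i-2$. Raising it by one produces distinct terms of $\Sigma_{i+1}$. So $\Sigma_i\le\frac9{16}\Sigma_{i+1}$. Also $\Sigma_{i+1}\ge2Z_2Z_{i-1}$, so the terms containing $Z_1$ are $o(1)\,i\,\Sigma_{i+1}$. Therefore
\[
N_i\ge\Big(i+1-\tfrac34(i-1)-o(1)\,i\Big)\Sigma_{i+1}\ge(1-o(1))\,\frac{i+7}2\,Z_{i-1}>0 .
\]
Moreover $D_i\le4+o(1)\,i$. If $D_i>0$, we get
\[
\frac{Z_{i-1}}{Z_i}\le\frac8{i+7}+o(1)\le\frac8{15}+o(1)<\frac9{16}.
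\]
This closes the induction.
\end{proof}

At the saddle $Z_1<0$, so all $D_i$ are positive. Thus all Taylor coefficients of $Y^{\rm s}$ of order at least $2$ are positive. At the source $D_i=2\sqrt3\,\lambda_1(R-i)$, so the $i$-th coefficient of $Y^\an$ is
\begin{equation}\label{eq:poles}
Y_i=\frac{c_i}{R-i},\qquad c_i=\frac{N_i}{6\lambda_1}.
\end{equation}
For large $R>i-1$, the number $c_i$ is positive and depends continuously on $R$. From now on $n$ is a large \emph{odd} integer and $R\in[n,n+1]$.

\medskip\noindent\textbf{Part II. From the center to the sonic point.} The equation for $\Psi$ in \eqref{eq:ODE} has the Briot--Bouquet form $\rho\Psi'=a\rho-2\Psi+\cdots$, with analytic higher order terms. Since $-2$ is not a positive integer, there is a unique analytic solution with $\Psi(0)=0$. It is odd and depends continuously on $a$. By \eqref{eq:second},
\[
\Psi'=\frac a3-\frac{2a}{15}\Big(1-\frac{a^2}9\Big)\rho^2+O(\rho^4).
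\]
For $0<\xi<1$ we have $0<A<3$. So $\mc F>0$ at $\lambda=a/3$ and $\mc F<0$ at $\lambda=\lambda_1$. It follows that
\begin{equation}\label{eq:trap}
\lambda_1<\Psi'<a/3<1\qquad\text{while }0<\xi<1 .
\end{equation}
Hence $\xi$ reaches $0$ at a finite $\rho_1$. We obtain a solution $Y^{\rm c}=\xi\lambda$ of \eqref{eq:Abel} on $(0,1)$.

For $\xi\le\frac12$, equation \eqref{eq:second} gives
\[
\xi\,(\lambda-\lambda_1)_\xi\ge\frac{R\lambda_1-\lambda}\lambda\,(\lambda-\lambda_1)-C\xi .
\]
By \eqref{eq:trap}, the fraction is at least $\frac{R-1}{R+1}\ge\frac12$. Integrating gives $\lambda-\lambda_1\les\xi^{1/2}$. The fraction is then at least $2$ for small $\xi$, and a second integration gives $\lambda-\lambda_1\les\xi$. Thus $Y^{\rm c}=\lambda_1\xi+O(\xi^2)$, uniformly for $R\in[n,n+1]$.

Let $i\in\{n,n+1\}$ and $|R-i|<1$. The polynomial $\hat Y=\sum_{l<i}Y_l\xi^l$ is defined even at $R=i$. When it is inserted in \eqref{eq:Abel}, the right side exceeds the left by $N_i\xi^i+O(\xi^{i+1})$. So $e=Y^{\rm c}-\hat Y$ satisfies
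\[
e_\xi=\Big(\frac G{2AY^{\rm c}\hat Y}-\frac{4-\xi}{2A}\Big)e-\frac{N_i\xi^i+O(\xi^{i+1})}{2A\hat Y}.
\]
Since $G'(0)=6R\lambda_1^2$, this has the form
\begin{equation}\label{eq:e}
\xi e_\xi=(R+O(\xi))\,e-(c_i+O(\xi))\,\xi^i
\end{equation}
on an interval $(0,\xi_1]$, locally uniformly in $R$. Variation of constants gives
\[
e=\xi^R(1+O(\xi))\Big(O(1)+\int_\xi^{\xi_1}(c_i+O(x))\,x^{i-R-1}dx\Big),
\]
where the term $O(1)$ does not depend on $\xi$. For $n<R<n+1$, we conclude from this and \eqref{eq:poles} that
\[
Y^{\rm c}-Y^\an=\mathsf C(R)\,\xi^R+o(\xi^R),\qquad \mathsf C(R)=\frac{c_i}{i-R}+O(1)\quad\text{as }R\to i .
\]

The function $\mathsf C$ is continuous on $(n,n+1)$, by dominated convergence. It tends to $-\infty$ as $R\downarrow n$ and to $+\infty$ as $R\uparrow n+1$. We fix a zero of $\mathsf C$. The difference $Y^{\rm c}-Y^\an$ then solves a homogeneous equation of the form \eqref{eq:e} and is $o(\xi^R)$, so it vanishes. Therefore $\Psi'=Y^\an(\xi)/\xi$ near $\rho_1$. This equation is regular, so $\Psi$ continues analytically through $\rho_1$, with $\Psi'(\rho_1)=\lambda_1$. By analyticity the continuation still solves \eqref{eq:ODE}.

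\medskip\noindent\textbf{Part III. From the sonic point to the light cone.} We first locate $Y^{\rm s}$. On $(\xi_*,0)$ we have $G<0$, so $(Y^2)_\xi>0$ where $Y$ is close to $0$. Hence $Y^{\rm s}$ cannot return to $0$ there. Also $A>3$, so $\lambda_\xi<0$ where $\lambda=\lambda_1$. Therefore $Y^{\rm s}$ is analytic on $[\xi_*,0)$, and $0<Y^{\rm s}/\xi<\lambda_1$ on $(\xi_*,0)$. It reaches the origin, and it is not a fast orbit.

Pringsheim's theorem states that a power series with nonnegative coefficients is singular at the positive point of its circle of convergence. By Part I, the series of $Y^{\rm s}$ at $\xi_*$ therefore converges on $[\xi_*,0)$. So the derivative of order $n+1$ of $Y^{\rm s}$ is positive on that interval. On the other hand $Y_{n+1}<0$, by \eqref{eq:poles}.

Thus $Y^{\rm s}-Y^\an$ has zero $n$-jet at $0$, and a positive derivative of order $n+1$ just to the left of $0$. Since $n+1$ is even, Taylor's formula gives
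\[
Y^\an<Y^{\rm s}<0\qquad\text{for small }\xi<0 .
\]
By uniqueness, our solution keeps $Y<Y^{\rm s}<0$ while $\xi>\xi_*$. For $\xi\le\xi_*$ we have $\sinh2\Psi\ge a$, so again $Y<0$. Hence, for $\rho>\rho_1$,
\[
\Psi'=\frac{\sinh2\Psi\coth\rho-a}{\cosh2\Psi-2}>0 .
\]
The right side stays bounded once we have left the sonic point, so $\Psi$ is global. Since $\cosh2\Psi=2$ means $\tanh\Psi=1/\sqrt3$, this and \eqref{eq:trap} prove \eqref{eq:profile_prop}.

If $\Psi$ were bounded, its limit would satisfy $\sinh2\Psi=a$. The orbit would then tend to the saddle and coincide with $Y^{\rm s}$, which we have excluded. So $\Psi\to\infty$ and $\Psi'=1+O(e^{-2\Psi}+e^{-2\rho})$. It follows that $\Psi-\rho$ is bounded.

\medskip\noindent\textbf{Part IV. Beyond the light cone.} Define $\mc T$ by \eqref{eq:ODE}. It is even and $\Psi$ is odd, so \eqref{eq:ansatz} is smooth in $t<-r$, including the axis. Write $\bar u=(\cosh\varkappa,\frac xr\sinh\varkappa)$, so that $\varkappa=\Psi-\rho$. The radial Euler equations are equivalent to
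\[
(\p_t+\mathsf c_\pm\p_r)(\varkappa\pm\sqrt3\log\bar T)=\mp\frac{2\tanh\varkappa}{r(\sqrt3\pm\tanh\varkappa)},\qquad \mathsf c_\pm=\frac{\sqrt3\tanh\varkappa\pm1}{\sqrt3\pm\tanh\varkappa}\in(-1,1).
\]
Put $\varkappa\pm\sqrt3\log\bar T=I_\pm(\mathsf z)\mp\sqrt3\beta\log r$, with $\mathsf z=t/r$. Then
\[
(1-\mathsf z\,\mathsf c_\pm)\,I_\pm'=\pm\sqrt3\beta\,\mathsf c_\pm\mp\frac{2\tanh\varkappa}{\sqrt3\pm\tanh\varkappa},\qquad \varkappa=\frac{I_++I_-}2 .
\]
The right side is bounded. As $\mathsf z\uparrow-1$, the function $\varkappa$ is bounded by Part III, so $1-\mathsf z\mathsf c_\pm$ stays away from $0$. Hence the solution continues smoothly through $\mathsf z=-1$. For $|\mathsf z|<1$ we have $1-\mathsf z\mathsf c_\pm\ge1-|\mathsf z|$, so it exists for all $\mathsf z<1$. Finally, $a\in(\sqrt3,2)$ means $\beta\in(\frac13,1-\frac1{\sqrt3})$. \qed

\subsection{Estimates on the collision operator}

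For a fixed positive mass, estimates of the following kind are classical \cite{DE1,GS}. We give proofs because we need them uniformly down to zero mass.

In this subsection the mass is denoted by $\mu$. We have $\mf s=2(\mu^2+p^0q^0-p\cdot q)\le4p^0q^0$, so $B\le4\sigma_1$. Evaluating in the centre-of-momentum frame gives
\begin{equation}\label{eq:invariant}
B\,d\omega=\frac{2\,\mf s\,\sigma}{p^0q^0p'^0q'^0}\,\boldsymbol\delta^4(p^\nu+q^\nu-p'^\nu-q'^\nu)\,dp'\,dq' ,
\end{equation}
where $\boldsymbol\delta$ is the Dirac mass. In particular $B\,d\omega\,dp\,dq$ is invariant under $(p,q)\leftrightarrow(p',q')$. Define
\begin{equation}\label{eq:GammaPhi}
\Gamma[\Phi](\varphi,\psi)(p)=\iint B\,\Phi(q)\big[\varphi(p')\psi(q')-\varphi(p)\psi(q)\big]\,d\omega\,dq .
\end{equation}

\begin{lemma}\label{lem:kernel}
The following hold uniformly in $\mu\ge0$.
\begin{enumerate}
\item[(i)] The gain and loss parts of \eqref{eq:GammaPhi} are each bounded in $L^2$ by $C\|\Phi\|_{L^2}\|\varphi\|_{L^2}\|\psi\|_{L^2}$.
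\item[(ii)] The operator $\varphi\mapsto\iint B\,\Phi(q,q')\varphi(p')\,d\omega\,dq$ has a kernel $\mathsf k$ that satisfies
\begin{align}
|\mathsf k(p,p')|&\les\frac1{p'^0|p-p'|}&&\text{if }|\Phi|\le e^{-cq^0},\label{eq:kernel0}\\
|\mathsf k(p,p')|&\les\frac{e^{-c|p-p'|/2}}{(|p|+|p'|)\,|p-p'|}&&\text{if }|\Phi|\le e^{-c(q^0+q'^0)}.\label{eq:kernel}
\end{align}
The same holds with the roles of $p'$ and $q'$ exchanged.
\item[(iii)] Let a kernel satisfy \eqref{eq:kernel}. Its restriction to the complement of $\{|p|,|p'|\le M,\ |p-p'|\ge1/M\}$ has $L^2$ operator norm at most $o(1)$ as $M\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Cauchy--Schwarz inequality in $B\,d\omega\,dq$ and the invariance of the measure.

For (ii), let $d^\nu=p^\nu-p'^\nu$. Integrating \eqref{eq:invariant} in $q'$ gives
\begin{equation}\label{eq:kformula}
\mathsf k(p,p')=\frac4{p^0p'^0}\int\mf s\,\sigma\,\Phi\;\boldsymbol\delta(2q_\nu d^\nu+d_\nu d^\nu)\,\one_{q^0+d^0>0}\,\frac{dq}{q^0},\qquad q'^\nu=q^\nu+d^\nu .
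\end{equation}
The integral of the Dirac mass over the direction of $q$ is at most $\pi/(|q||p-p'|)$. With $\mf s\le4p^0q^0$, this gives \eqref{eq:kernel0}. On the support of the integrand we also have
\[
q^0+q'^0\ge|p-p'|,\qquad \mf s\le4\min(p^0,p'^0)\,(q^0+q'^0).
\]
These give \eqref{eq:kernel}. Once $\sigma$ is bounded by $\sigma_1$, the measure is symmetric in $p'$ and $q'$.

The right side of \eqref{eq:kernel} is symmetric. Its integral in $p'$ is $O((1+|p|)^{-1})$, and its integral over $|p-p'|<1/M$ is $O(1/M)$. Schur's test gives (iii).
\end{proof}

\begin{lemma}[Uniform spectral gap]\label{lem:gap}
Let $J=\exp(\vartheta_\nu p^\nu)$, with $\vartheta$ in a compact set of future directed timelike vectors, and let $\mu\in[0,1]$. Then $\nu_J=\iint BJ(q)\,d\omega\,dq\ge c$. The operator
\[
\sL_J\psi=J^{-1/2}\big(Q(J,J^{1/2}\psi)+Q(J^{1/2}\psi,J)\big)
\]
is bounded and self-adjoint on $L^2$. Its null space $\mc Z$ is spanned by $J^{1/2}$ and $J^{1/2}p^\nu$, and
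\[
-\langle\sL_J\psi,\psi\rangle\ge c\,\operatorname{dist}(\psi,\mc Z)^2 .
\]
The constant $c$ depends only on $\sigma_0$ and on the compact set.
\end{lemma}

\begin{proof}
If $p\cdot q\le0$ and $|q|\ge2$, then $\mf g\sqrt{\mf s}\ge\mf g^2=2(p^0q^0-p\cdot q-\mu^2)\ge p^0q^0$. This gives $\nu_J\ge c$. With $\varphi=J^{-1/2}\psi$, the symmetries of \eqref{eq:invariant} show that $\sL_J$ is symmetric and that
\[
-\langle\sL_J\psi,\psi\rangle=\frac14\iiint BJ(p)J(q)\big(\varphi(p')+\varphi(q')-\varphi(p)-\varphi(q)\big)^2\,d\omega\,dp\,dq .
\]
This is monotone in $\sigma$, so we may assume that $\sigma=\sigma_0$.

\textbf{The null space.} Suppose that the integral vanishes. The Lorentz group acts transitively on the mass shell, with the vertex removed if $\mu=0$. Mollifying over the group, we approximate $\varphi$ by smooth collision invariants. So we may assume that $\varphi$ is smooth. Then $\varphi(p)+\varphi(q)=\Xi(p^\nu+q^\nu)$, with $\Xi$ smooth on $\{\mf s>4\mu^2\}$.

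Differentiating once in $p$ and once in $q$ gives $D^2\Xi(X,X')=0$, for $X$ tangent to the shell at $p$ and $X'$ tangent at $q$. In the centre-of-momentum frame, $p=|p|\omega=-q$ with $\omega$ arbitrary. Let $e\perp\omega$. We choose in turn
\[
X=X'=(0,e);\qquad X=(|p|,p^0\omega),\ X'=(0,e);\qquad X=(|p|,p^0\omega),\ X'=(|p|,-p^0\omega).
\]
These show that the spatial, mixed and temporal entries of $D^2\Xi$ vanish. Hence $\Xi$ is affine, and $\varphi$ is affine in $p^\nu$.

\textbf{The gap.} Write $\sL_J=-\nu_J+\sK_J$. The gain part of $\sK_J$ is as in Lemma \ref{lem:kernel}(ii), with $\Phi=2\sqrt{J(q)J(q')}$. The kernel of the other part decays exponentially in both variables. So the kernel of $\sK_J$ satisfies \eqref{eq:kernel}.

For non-collinear $p,p'$, this kernel is continuous in $(\mu,\vartheta)$. Indeed, in \eqref{eq:kformula} the Dirac mass fixes the cosine of the angle between $q$ and $p-p'$. That cosine is continuous in $(\mu,|q|)$ and equals $\pm1$ for finitely many $|q|$, so dominated convergence applies. On $\{|p|,|p'|\le M,\ |p-p'|\ge1/M\}$ the kernel is uniformly bounded, hence continuous in $(\mu,\vartheta)$ in the Hilbert--Schmidt norm. By Lemma \ref{lem:kernel}(iii), $\sK_J$ is compact and depends continuously on $(\mu,\vartheta)$ in operator norm.

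Suppose that there is no uniform gap. Then there are convergent parameters $(\mu_i,\vartheta_i)$ and unit vectors $\psi_i\perp\mc Z_i$ with $\langle\sL_{J_i}\psi_i,\psi_i\rangle\to0$ and $\psi_i\rightharpoonup\psi$. The operators $-\sL_{J_i}$ are nonnegative and uniformly bounded, so $\sL_{J_i}\psi_i\to0$. The functions $\nu_{J_i}^{-1}$ converge boundedly almost everywhere. Hence
\[
\psi_i=\nu_{J_i}^{-1}\big(\sK_{J_i}\psi_i-\sL_{J_i}\psi_i\big)
\]
converges strongly. The limit is a unit vector that lies in the null space of the limiting operator and is orthogonal to it. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACI} H. Andr\'easson, S. Calogero, R. Illner. On blowup for gain-term-only classical and relativistic Boltzmann equations. \emph{Math. Methods Appl. Sci.} 27 (2004).

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang. Finite time singularities in the Landau equation with very hard potentials. arXiv:2602.05981.

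\bibitem{Bi} K. Bichteler. On the Cauchy problem of the relativistic Boltzmann equation. \emph{Comm. Math. Phys.} 4 (1967).

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. arXiv:2208.09445.

\bibitem{Ca} R. E. Caflisch. The fluid dynamic limit of the nonlinear Boltzmann equation. \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani. Non-radial implosion for compressible Euler and Navier-Stokes in $\T^3$ and $\R^3$. arXiv:2310.05325.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, V. Vicol. Vorticity blowup in 2D compressible Euler equations. arXiv:2407.06455.

\bibitem{DE1} M. Dudy\'nski, M. L. Ekiel-Je\.zewska. On the linearized relativistic Boltzmann equation. I. \emph{Comm. Math. Phys.} 115 (1988).

\bibitem{DE2} M. Dudy\'nski, M. L. Ekiel-Je\.zewska. Global existence proof for relativistic Boltzmann equation. \emph{J. Stat. Phys.} 66 (1992).

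\bibitem{EN} K.-J. Engel, R. Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{GS} R. T. Glassey, W. A. Strauss. Asymptotic stability of the relativistic Maxwellian. \emph{Publ. Res. Inst. Math. Sci.} 29 (1993).

\bibitem{GHS} W. Golding, C. Henderson, L. Silvestre. Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations. arXiv:2605.20426.

\bibitem{IY} Y. Ilyashenko, S. Yakovenko. \emph{Lectures on Analytic Differential Equations}. Amer. Math. Soc., 2008.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou. On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970.

\bibitem{KS} K. U. Kristiansen, P. Szmolyan. Analytic weak-stable manifolds in unfoldings of saddle-nodes. arXiv:2403.01488.

\bibitem{LNST} H. Lee, E. Nungesser, J. Stalker, P. Tod. The massless Boltzmann equation in Minkowski spacetime. arXiv:2606.30437.

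\bibitem{MU} T. Makino, S. Ukai. Local smooth solutions of the relativistic Euler equation. \emph{J. Math. Kyoto Univ.} 35 (1995).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel. On the implosion of a compressible fluid I, II. \emph{Ann. of Math.} 196 (2022), 567--778 and 779--889.

\bibitem{Ro} C. Rousseau. The equivalence problem in analytic dynamics for $1$-resonance. arXiv:2011.12456.

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang. Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases. arXiv:2501.15701.

\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang. Self-similar imploding solutions of the relativistic Euler equations. arXiv:2403.11471.

\bibitem{SS} J. Speck, R. M. Strain. Hilbert expansion from the Boltzmann equation to relativistic fluids. \emph{Comm. Math. Phys.} 304 (2011).

\bibitem{SY} R. M. Strain, S.-B. Yun. Spatially homogeneous Boltzmann equation for relativistic particles. \emph{SIAM J. Math. Anal.} 46 (2014).

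\end{thebibliography}

\end{document}
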